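\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\0}{\mathbf{0}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bla}{\boldsymbol{\lambda}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\Mor}{Mor}
\DeclareMathOperator{\rank}{rank}
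\DeclareMathOperator{\Crit}{Crit}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Rational curves and leading forms]{Rational curves on complete intersections and leading forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short algebraic proof of the theorems of Browning, Vishe and Yamagishi on the irreducibility and dimension of spaces of rational curves on a smooth complete intersection of low degree. The circle method is replaced by a degeneration of the defining equations and a dimension count. The number of variables needed, previously exponential in the degree, becomes linear, or quadratic if the curves must pass through prescribed points.
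\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Spaces of rational curves}

Fix integers $d\geq 2$ and $R\geq 1$, and a field $k$ of characteristic zero or greater than $d$. Throughout the paper, $X\subset\PP^{n-1}$ is a smooth complete intersection over $k$, defined by forms $f_1,\dots,f_R$ of degree $d$. Write $\Mor_e(\PP^1,X)$ for the scheme of morphisms $\PP^1\to X$ of degree $e\geq 1$, and $\mathcal{M}_{0,0}(X,e)$ for its quotient stack by $\mathrm{PGL}_2$. Counting variables and equations suggests that the latter has dimension
$$
\mu(e,R)=e(n-dR)+n-R-4.
$$

For \emph{general} $X$, geometric methods confirm this, together with irreducibility, in a range where $n$ is linear in $dR$. We refer to Harris, Roth and Starr \cite{HRS} and Riedl and Yang \cite{RY} for hypersurfaces, and to Beheshti and Kumar \cite{BK} for complete intersections. Less has been obtained in this way for \emph{every} smooth $X$. Coskun and Starr \cite{CS} treat cubic hypersurfaces, and Beheshti and Riedl \cite{BR} find the dimension for hypersurfaces when $n$ is large in terms of both $d$ and $e$. The results that are uniform in $e$, for arbitrary $d$, have come from the circle method over function fields. It was applied to hypersurfaces by Browning and Vishe \cite{BV}, and the range was improved to $n>(2d-1)2^{d-1}$ by Browning and Sawin \cite{BS}. Browning, Vishe and Yamagishi \cite[Thm.~1.1]{BVY} then showed that $\mathcal{M}_{0,0}(X,e)$ is an irreducible local complete intersection of dimension $\mu(e,R)$ whenever
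\begin{equation}\label{eq:old}
n\geq
\begin{cases}
33R & \text{if $d=2$,}\\
\bigl(d(d-1)2^{d+1}+1\bigr)R & \text{if $d\geq 3$.}
\end{cases}
\end{equation}
Our first aim is an elementary proof of their theorem, in the following stronger form.

\begin{theorem}\label{t:1}
Suppose that $n\geq (3d+1)R$. Then, for every $e\geq 1$, the stack $\mathcal{M}_{0,0}(X,e)$ is a geometrically irreducible, normal local complete intersection of dimension $\mu(e,R)$.
\end{theorem}

Linear growth in $d$ cannot be avoided. For even $n$, the Fermat hypersurface contains a linear space of dimension $n/2-1$ over $\bar k$. The degree $e$ morphisms to this space form a family of dimension $n(e+1)/2-1$, which exceeds $\mu(e,1)+3$ if $n<2d$ and $e$ is large.

Next, take distinct points $p_1,\dots,p_b\in\PP^1(k)$ and arbitrary points $y_1,\dots,y_b\in X(k)$. Let $\mathrm{M}_{e,b}\subset\Mor_e(\PP^1,X)$ be the subscheme of morphisms sending $p_j$ to $y_j$ for each $j$. The second main result of \cite{BVY}, Theorem~1.2 there, states that $\mathrm{M}_{e,b}$ is irreducible of the expected dimension if \eqref{eq:old} holds and $e\geq(d+1+R)b$. Our argument covers this too, and weakens both hypotheses.

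\begin{theorem}\label{t:2}
Suppose that $n\geq (d+1)(2d-1)R$, that $b\geq 1$ and that $e\geq (d+1)b$. Then $\mathrm{M}_{e,b}$ is a non-empty, geometrically irreducible, normal local complete intersection of dimension
$$
e(n-dR)+(n-1-R)(1-b).
$$
\end{theorem}

For intersections of cubics, for example, \eqref{eq:old} asks for $n\geq 97R$, whereas Theorems~\ref{t:1} and~\ref{t:2} ask for $n\geq 10R$ and $n\geq 20R$, respectively. The paper \cite{BVY} also contains two arithmetic results over a fixed finite field, its Theorems~1.3 and~1.4, which we do not consider.

There has been more recent progress for hypersurfaces. Burel \cite{Burel} treats curves of any genus with jet conditions by a motivic circle method, with $n$ exponential in $d$. Hase-Liu \cite{HL} proves Birch's asymptotic formula over $\mathbb{F}_q(t)$ for $n>2d(d-1)$ and large $q$, using Katz's cohomological bounds for exponential sums in place of Weyl differencing. Mishra \cite[\S 1]{Mishra} reports that Hase-Liu has a forthcoming application to spaces of morphisms, in a range quadratic in $d$.

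\subsection*{Outline of the argument}

We use no exponential sums, point counts, cohomology or Bend-and-Break. The only tools are elementary dimension theory, the Jacobian criterion and Serre's criterion for normality.

Put $\f=(f_1,\dots,f_R)$. We study the equation $\f(\g)=\0$ in a vector $\g$ of polynomials of degree at most $e$. Write $\g=\x+t\h$ with $\x$ constant, and give $\h$ more weight than $\x$. The terms of highest weight then say that $\h$ is a curve of degree $e-1$ on $X$, with a line attached at $\h(0)$. A dimension count and induction on $e$ show that these new equations are non-singular in codimension one, and this property passes back to the original equations. They therefore define a normal cone, which must be irreducible. Theorem \ref{t:2} follows from the same count, with a curve of degree $d$ attached at each $p_j$ in place of the line.

Several of the ingredients have antecedents. Attaching teeth to a curve to form a comb goes back to Koll\'ar, Miyaoka and Mori \cite{KMM}, and reducing to lines by induction on $e$ is the strategy of \cite{HRS}. The degeneration to leading forms is standard \cite[\S 15.8]{Eis}. So is the deduction of irreducibility from a small singular locus, which is used systematically by Ananyan and Hochster \cite{AH}. In Lemma \ref{l:tooth}, the restriction to a diagonal is Birch's device \cite[Lemma 3.3]{Birch}. The closest precedent for the rest of that lemma is the work of Hase-Liu \cite[\S 4]{HL}, who takes weighted leading forms of Jacobian equations and selects the coefficients whose index is divisible by $d-1$. What we add is a degeneration of the space of curves itself. It confines the Jacobian estimate to curves of degree $1$ or $d$, and makes the circle method unnecessary.

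\section{Background on systems of polynomials}

Both theorems may be checked after extending the ground field, so from now on $k$ is algebraically closed. The empty set has dimension $-\infty$.

\subsection{Cones and good systems}

Assigning positive integer weights $v_1,\dots,v_N$ to the coordinates of $\AA^N$ gives an action $\tau\cdot\x=(\tau^{v_1}x_1,\dots,\tau^{v_N}x_N)$ of $\Gm$. By a \emph{cone} we mean a closed subset that is stable under such an action. Every irreducible component of a cone $C$ is a cone, and so contains the origin. Hence $C$ is connected, and Krull's principal ideal theorem gives
\begin{equation}\label{eq:krull}
\dim C\leq r+\dim\bigl(C\cap\{\phi_1=\dots=\phi_r=0\}\bigr)
\end{equation}
for any polynomials $\phi_1,\dots,\phi_r$ that vanish at the origin.

For a system $\bQ=(Q_1,\dots,Q_M)$ of polynomials in $N$ variables, let $V(\bQ)\subset\AA^N$ be its zero scheme, and put
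$$
\Sigma(\bQ)=\{\x\in V(\bQ):\rank(\partial\bQ/\partial\x)<M\}.
$$

\begin{defi}
The system $\bQ$ is \emph{good} if $\dim\Sigma(\bQ)\leq N-M-2$.
\end{defi}

Suppose that $\bQ$ is good. Every component of $V(\bQ)$ has dimension at least $N-M$, and outside $\Sigma(\bQ)$ the scheme is smooth of exactly this dimension. Thus $V(\bQ)$, if non-empty, is a complete intersection of pure dimension $N-M$ which is regular in codimension one. It is then normal, by Serre's criterion in the form \cite[Prop.~II.8.23]{Har}: a local complete intersection in a smooth variety is normal if and only if it is regular in codimension one.

\subsection{Leading forms}

Give the variables positive integer weights, and choose integers $w_1,\dots,w_M\geq 1$ such that no monomial of $Q_i$ has weight greater than $w_i$. Let $Q_i^*$ be the part of $Q_i$ of weight exactly $w_i$, which may be zero. We call $\bQ^*=(Q_1^*,\dots,Q_M^*)$ a \emph{leading system} of $\bQ$.

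\begin{lemma}\label{l:lead}
Let $\bQ^*$ be a leading system of $\bQ$.
\begin{enumerate}
\item[(i)] We have $\dim V(\bQ)\leq\dim V(\bQ^*)$.
\item[(ii)] If $\bQ^*$ is good, then $\bQ$ is good and $V(\bQ)$ is non-empty and irreducible.
\end{enumerate}
\end{lemma}

\begin{proof}
Introduce a variable $z$ of weight $1$ and put $\widetilde Q_i(\x,z)=z^{w_i}Q_i(z^{-1}\cdot\x)$. This is a weighted homogeneous polynomial, equal to $Q_i$ at $z=1$ and to $Q_i^*$ at $z=0$. For a cone $C\subset\AA^{N+1}$, let $C_0$ and $C_1$ be its slices at $z=0$ and $z=1$. Since $C\cap\{z\neq0\}\cong C_1\times\Gm$, the inequality \eqref{eq:krull} gives
\begin{equation}\label{eq:slice}
\dim C_1+1\leq\dim C\leq\dim C_0+1.
\end{equation}
Part (i) is the case $C=V(\widetilde\bQ)$.

For (ii), let $C$ be the set of points of $V(\widetilde\bQ)$ at which $\rank(\partial\widetilde\bQ/\partial\x)<M$. It is a cone, because the action only rescales the rows and columns of this matrix. We have $C_0=\Sigma(\bQ^*)$, $C_1=\Sigma(\bQ)$ and $\Sigma(\widetilde\bQ)\subset C$, so \eqref{eq:slice} shows that both $\bQ$ and $\widetilde\bQ$ are good. Hence the cone $V(\widetilde\bQ)$ is normal and connected, and so irreducible, of dimension $N+1-M$. Its slice at $z=0$ has dimension $N-M$. The complement of this slice, which is $V(\bQ)\times\Gm$, is therefore non-empty and irreducible.
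\end{proof}

\subsection{A consequence of smoothness}

Let $J(\x)$ be the $R\times n$ Jacobian matrix of $\f$. Since $X$ is smooth, $J(\x)$ has rank $R$ at every non-zero solution of $\f(\x)=\0$. We regard elements of $k^R$ as row vectors when they multiply $J$.

\begin{lemma}\label{l:smooth}
Let $\bla\in k^R$ be non-zero, let $W\subset\AA^{N+n}$ be a cone and let $\iota:\AA^n\to\AA^{N+n}$ be an injective linear map. Suppose that $\bla J(\bv)=\0$ whenever $\iota(\bv)\in W$. Then $\dim W\leq N+R-1$.
\end{lemma}

\begin{proof}
We may assume that $\lambda_1\neq0$. Cut $W$ by the $N$ linear equations defining the image of $\iota$, and then by $f_2(\bv)=\dots=f_R(\bv)=0$. At any remaining point, Euler's identity gives $d\,\bla.\f(\bv)=\bla J(\bv)\bv=0$, whence $\f(\bv)=\0$. As $\rank J(\bv)<R$, we must have $\bv=\0$. Now apply \eqref{eq:krull}.
\end{proof}

\section{Teeth and combs}

\subsection{Teeth}

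For $\gamma(u)=\x_0+\x_1u+\dots+\x_\delta u^\delta$, with $\x_i\in\AA^n$, expand
\begin{equation}\label{eq:expand}
\f(\gamma(u))=\sum_r\bF_r(\x_0,\dots,\x_\delta)u^r,\qquad
J(\gamma(u))=\sum_rJ_r(\x_0,\dots,\x_\delta)u^r.
\end{equation}
The chain rule gives $\partial\bF_r/\partial\x_i=J_{r-i}$, where $J_r=0$ for $r<0$.

\begin{defi}
A \emph{tooth} is a system $\bT(\x,\y)$ of $M$ polynomials in $(\x,\y)\in\AA^N\times\AA^n$, of one of the following two kinds.
\begin{enumerate}
\item[(a)] For the \emph{line tooth}, take $\delta=1$, $\x=\x_0$, $\y=\x_1$ and $\bT=(\bF_0,\dots,\bF_{d-1})$. Here $N=n$ and $M=dR$.
\item[(b)] Let $\ba\neq\0$ satisfy $\f(\ba)=\0$. For the \emph{tooth through $\ba$}, take $\delta=d$, fix $\x_0=\ba$, and put $\x=(\x_1,\dots,\x_{d-1})$, $\y=\x_d$ and $\bT=(\bF_1,\dots,\bF_{d^2-1})$. Here $N=(d-1)n$ and $M=(d^2-1)R$.
\end{enumerate}
\end{defi}

In either case, given that $\f(\y)=\0$, the equations $\bT=\0$ say that $\f(\gamma(u))$ vanishes identically. Define
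$$
\Crit(\bT)=\{(\x,\y)\in\AA^{N+n}:\rank(\partial\bT/\partial\x)<M\}.
$$

\begin{lemma}\label{l:tooth}
For any tooth, $\dim\Crit(\bT)\leq N+M+R-2$.
\end{lemma}

\begin{proof}
Let $\bal\in k^M$ be non-zero, with one block $\bal_r\in k^R$ for each $\bF_r$ in $\bT$. Let $C_{\bal}\subset\AA^{N+n}$ be the set on which $\bal\,\partial\bT/\partial\x=\0$. It is defined by the equations
\begin{equation}\label{eq:crit}
\sum_r\bal_rJ_{r-i}=\0,
\end{equation}
one for each block $\x_i$ of $\x$. Since $\Crit(\bT)$ is the union of the sets $C_{\bal}$ over $[\bal]\in\PP^{M-1}$, it suffices to prove that $\dim C_{\bal}\leq N+R-1$. Let $\rho$ be the largest index with $\bal_\rho\neq\0$, and put $\bla=\bal_\rho$.

In case (a), give $\x_0$ weight $1$ and $\x_1$ weight $2$, so that $J_r$ has weight $d-1+r$. Then \eqref{eq:crit}, with $i=0$, has leading system $\bla J_\rho$. On the diagonal $\x_0=\x_1=\bv$ we have $J(\gamma(u))=(1+u)^{d-1}J(\bv)$, and so $J_\rho=\binom{d-1}{\rho}J(\bv)$. The binomial coefficient is non-zero in $k$, since $0\leq\rho\leq d-1$. The bound follows from Lemmas \ref{l:lead}(i) and \ref{l:smooth}.

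In case (b), give $\x_i$ weight $i$ for $1\leq i\leq d$, so that $J_r$ has weight $r$. As $1\leq\rho\leq(d-1)(d+1)$, we can write
$$
\rho=(d-1)\ell+i,\qquad 1\leq i\leq d-1,\quad 0\leq\ell\leq d.
$$
Consider \eqref{eq:crit} for this $i$. If $\ell=0$ it reads $\bla J(\ba)=\0$, which is false, and so $C_{\bal}$ is empty. If $\ell\geq1$ it has leading system $\bla J_{(d-1)\ell}$. On the subspace where $\x_\ell=\bv$ and the other variables vanish, we have $\gamma(u)=\ba+\bv u^\ell$, and so $J_{(d-1)\ell}=J(\bv)$. The same two lemmas complete the proof.
\end{proof}

We shall apply this under the assumption
\begin{equation}\label{eq:n}
n\geq 2M+(d+1)R,
\end{equation}
when it gives
\begin{equation}\label{eq:tooth}
\dim\Crit(\bT)\leq (N-M)+(n-dR)-2.
\end{equation}
For the line tooth, \eqref{eq:n} is the bound on $n$ in Theorem \ref{t:1}. For the tooth through a point, it is the bound in Theorem \ref{t:2}, which is the more restrictive of the two.

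\subsection{Combs}

Let $\Pol_e$ be the space of polynomials in $k[t]$ of degree at most $e$, with $\Pol_{-1}=\{0\}$. For $e\geq0$, let $\bE_e$ be the system formed by the $R(de+1)$ coefficients of $\f(\h)$, viewed as polynomials in $\h\in\Pol_e^n$. Put $Z_e=V(\bE_e)$ and
$$
D(e)=n(e+1)-R(de+1)=e(n-dR)+n-R.
$$
The next lemma shows that goodness is preserved when teeth are attached to $\h$.

\begin{lemma}\label{l:comb}
Suppose that $\bE_0,\dots,\bE_e$ are good. Let $c_1,\dots,c_b\in k$ be distinct, with $b\leq e+1$, and let $\bT_1,\dots,\bT_b$ be teeth satisfying \eqref{eq:n}. Then the system
\begin{equation}\label{eq:comb}
\bE_e(\h),\quad \bT_1\bigl(\x^{(1)},\h(c_1)\bigr),\quad\dots,\quad\bT_b\bigl(\x^{(b)},\h(c_b)\bigr),
\end{equation}
in the variables $\h,\x^{(1)},\dots,\x^{(b)}$, is good.
\end{lemma}

\begin{proof}
We first claim that the $\h\in Z_e$ taking prescribed values at $s$ of the points $c_j$ form a set of dimension at most
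\begin{equation}\label{eq:fibre}
D(e-s)=D(e)-s(n-dR).
\end{equation}
Such an $\h$ has the form $\h_0+m\h'$, where $\h_0\in\Pol_{s-1}^n$ is fixed, $m$ is the product of the relevant $t-c_j$, and $\h'\in\Pol_{e-s}^n$. If $s=e+1$ then there is at most one $\h$, and $D(-1)=(d-1)R\geq0$. Otherwise, the part of $\f(\h_0+m\h')$ of degree $d$ in $\h'$ is $m^d\f(\h')$. Thus Lemma \ref{l:lead}(i) bounds the dimension by $\dim Z_{e-s}=D(e-s)$, as claimed.

Let $N_j,M_j$ be the parameters of $\bT_j$, and put $\Delta=D(e)+\sum_j(N_j-M_j)$. We must show that the set $\Sigma$ associated to \eqref{eq:comb} has dimension at most $\Delta-2$. Partition $\Sigma$ according to the set $S$ of indices $j$ for which $(\x^{(j)},\h(c_j))\in\Crit(\bT_j)$. If $j\notin S$ and $\h$ is given, then the Jacobian criterion confines $\x^{(j)}$ to a set of dimension at most $N_j-M_j$.

Suppose that $S$ is empty. The Jacobian matrix of \eqref{eq:comb} is block triangular, and its diagonal blocks $\partial\bT_j/\partial\x^{(j)}$ have full row rank. The remaining diagonal block therefore does not, which means that $\h\in\Sigma(\bE_e)$. Since $\dim\Sigma(\bE_e)\leq D(e)-2$, this part of $\Sigma$ has dimension at most $\Delta-2$.

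Suppose that $\#S=s\geq1$. Choose first the pairs $(\x^{(j)},\h(c_j))$ for $j\in S$, then $\h$, and then the remaining $\x^{(j)}$. By \eqref{eq:tooth} and \eqref{eq:fibre}, this part of $\Sigma$ has dimension at most
$$
\sum_{j\in S}(N_j-M_j+n-dR-2)+D(e)-s(n-dR)+\sum_{j\notin S}(N_j-M_j),
$$
which equals $\Delta-2s$.
\end{proof}

\section{Application of the degeneration}

We now exhibit \eqref{eq:comb} as a leading system for each of the two problems.

\subsection{Splitting off a line}

\begin{prop}\label{p:1}
Suppose that $n\geq(3d+1)R$. Then, for every $e\geq0$, the system $\bE_e$ is good and $Z_e$ is irreducible of dimension $D(e)$.
\end{prop}

\begin{proof}
By Lemma \ref{l:lead}(ii) it suffices to find a good leading system of $\bE_e$, which we do by induction on $e$. The system $\bE_0=\f$ is its own leading system, and it is good because $\Sigma(\f)=\{\0\}$ and $n\geq R+2$.

For $e\geq1$, write $\g\in\Pol_e^n$ as $\g=\x+t\h$, with $\x\in\AA^n$ and $\h\in\Pol_{e-1}^n$. Give $\x$ weight $1$ and the coefficients of $\h$ weight $2$. Taking $\delta=1$ in \eqref{eq:expand}, we have
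$$
\f(\g)=\sum_{r=0}^{d}t^r\,\bF_r(\x,\h(t)),
$$
where the $r$th summand has weight $d+r$ and $\bF_d(\x,\h)=\f(\h)$. For $r<d$, the coefficient of $t^r$ in $\f(\g)$ therefore has leading part $\bF_r(\x,\h(0))$, in weight $d+r$. For $r\geq d$, its leading part, in weight $2d$, is the coefficient of $t^{r-d}$ in $\f(\h)$. So the leading system is $\bE_{e-1}(\h)$ with one line tooth attached at $c_1=0$. This is good, by Lemma \ref{l:comb} and the induction hypothesis.
\end{proof}

\subsection{Splitting off the marked points}

Let $c_1,\dots,c_b\in k$ be distinct and let $\ba_1,\dots,\ba_b$ be non-zero solutions of $\f=\0$. Consider the scheme
$$
Y_e(\ba_1,\dots,\ba_b)=\{\g\in Z_e:\g(c_j)=\ba_j\text{ for }1\leq j\leq b\}.
$$
Put $m=(t-c_1)\cdots(t-c_b)$, and let $\bs\in\Pol_{b-1}^n$ be determined by $\bs(c_j)=\ba_j$. The interpolation conditions say that $\g$ lies in the affine space $\bs+m\Pol_{e-b}^n$, on which $\f(\g)$ is always divisible by $m$. Inside this space, $Y_e(\ba_1,\dots,\ba_b)$ is defined by the $R(de+1-b)$ coefficients of $\f(\g)/m$.

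\begin{prop}\label{p:2}
Suppose that $n\geq(d+1)(2d-1)R$, that $b\geq1$ and that $e\geq(d+1)b-1$. Then this system is good, and $Y_e(\ba_1,\dots,\ba_b)$ is irreducible of dimension $D(e)-b(n-R)$.
\end{prop}

\begin{proof}
Expand in base $m$, writing
\begin{align*}
\g&=\bs+m\x_1+\dots+m^{d-1}\x_{d-1}+m^d\h,\\
\f(\g)&=m\bG_1+\dots+m^{d^2-1}\bG_{d^2-1}+m^{d^2}\bH,
\end{align*}
with $\x_i\in\Pol_{b-1}^n$, $\h\in\Pol_{e-db}^n$, $\bG_r\in\Pol_{b-1}^R$ and $\bH\in\Pol_{d(e-db)}^R$. Evaluation at $c_1,\dots,c_b$ identifies $\Pol_{b-1}$ with $k^b$. After invertible linear changes, we may therefore take the variables to be the $\x_i(c_j)$ and the coefficients of $\h$, and the equations to be the $\bG_r(c_j)$ and the coefficients of $\bH$.

Give $\x_i$ weight $i$ and $\h$ weight $d$. Taking $\delta=d$ in \eqref{eq:expand}, we have
$$
\f(\g)=\sum_{r=0}^{d^2}m^r\,\bF_r(\bs,\x_1,\dots,\x_{d-1},\h),
$$
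where the $r$th summand has weight $r$ and $\bF_{d^2}=\f(\h)$. Expansion in base $m$ is $k$-linear, and the $r$th summand does not affect $\bG_{r'}$ for $r'<r$. Hence the leading part of $\bG_r(c_j)$, in weight $r$, is
$$
\bF_r\bigl(\ba_j,\x_1(c_j),\dots,\x_{d-1}(c_j),\h(c_j)\bigr),
$$
and the leading part of $\bH$, in weight $d^2$, is $\f(\h)$. So the leading system is $\bE_{e-db}(\h)$ with the tooth through $\ba_j$ attached at $c_j$, for each $j$. Since $b\leq e-db+1$, this is good by Proposition \ref{p:1} and Lemma \ref{l:comb}. We conclude by Lemma \ref{l:lead}(ii), noting that $n(e+1-b)-R(de+1-b)=D(e)-b(n-R)$.
\end{proof}

\section{Geometric deductions}

We say that $\g\in\Pol_e^n$ has a \emph{base point} if $\g\in\Pol_{e-1}^n$, or if $\g(c)=\0$ for some $c\in k$. The tuples in $Z_e$ without base points form an open subscheme $Z_e^\circ$, and $\Mor_e(\PP^1,X)$ is the quotient of $Z_e^\circ$ by the free scaling action of $\Gm$ (see \cite[\S 2.1]{Deb}).

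\begin{proof}[Proof of Theorem \ref{t:1}]
By Proposition \ref{p:1}, the scheme $Z_e$ is an irreducible normal complete intersection of dimension $D(e)$. A tuple in $Z_e$ with a base point lies in $Z_{e-1}$, or in $(t-c)Z_{e-1}$ for some $c\in k$. These tuples form a set of dimension at most $D(e-1)+1<D(e)$, and so $Z_e^\circ$ is non-empty. The maps
$$
Z_e^\circ\to\Mor_e(\PP^1,X)\to\mathcal{M}_{0,0}(X,e)
$$
are torsors under $\Gm$ and $\mathrm{PGL}_2$, and so are smooth and surjective. Hence $\mathcal{M}_{0,0}(X,e)$ is an irreducible normal local complete intersection of dimension $D(e)-4=\mu(e,R)$.
\end{proof}

\begin{remark}
Theorem \ref{t:1} remains true if multiple covers are excluded from $\mathcal{M}_{0,0}(X,e)$. For a divisor $a\geq2$ of $e$, the $a$-fold covers form a family of dimension at most $\mu(e/a,R)+2a-2$. This is less than $\mu(e,R)$, because $e-e/a\geq a-1$ and $n-dR>2$.
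\end{remark}

\begin{proof}[Proof of Theorem \ref{t:2}]
Choose the coordinate $t$ so that each $p_j$ is a finite point $c_j$, and choose vectors $\ba_j$ representing the $y_j$. A morphism in $\mathrm{M}_{e,b}$ has a unique representative $\g$ with $\g(c_1)=\ba_1$. Thus $\mathrm{M}_{e,b}$ is the open subscheme of tuples without base points in the family $\pi:\mathcal{Y}\to\Gm^{b-1}$ whose fibre over $(\tau_2,\dots,\tau_b)$ is
$$
Y_e(\ba_1,\tau_2\ba_2,\dots,\tau_b\ba_b).
$$
By Proposition \ref{p:2}, every fibre is irreducible of dimension $\Delta=D(e)-b(n-R)$.

The scheme $\mathcal{Y}$ is cut out of $\Gm^{b-1}\times\Pol_{e-b}^n$ by $R(de+1-b)$ equations, so each of its components has dimension at least $\Delta+b-1$. Each component must therefore dominate $\Gm^{b-1}$ with general fibre of dimension $\Delta$, and so it contains the whole general fibre of $\pi$. It follows that there is only one component, and that its dimension is
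$$
\Delta+b-1=e(n-dR)+(n-1-R)(1-b).
$$
In particular, $\mathcal{Y}$ is a local complete intersection. Since the equations form a good system on every fibre, $\mathcal{Y}$ is regular in codimension one, and hence normal.

It remains to show that $\mathrm{M}_{e,b}$ is non-empty. Suppose that $\g\in Y_e(\ba_1,\dots,\ba_b)$ has a base point. Then either $\g\in Y_{e-1}(\ba_1,\dots,\ba_b)$, or
$$
\g\in(t-c)\,Y_{e-1}\Bigl(\frac{\ba_1}{c_1-c},\dots,\frac{\ba_b}{c_b-c}\Bigr)
$$
for some $c\in k\setminus\{c_1,\dots,c_b\}$. Proposition \ref{p:2} applies in degree $e-1$, because $e\geq(d+1)b$. These $\g$ therefore form a set of dimension at most $\Delta-(n-dR)+1<\Delta$, and so some element of $Y_e(\ba_1,\dots,\ba_b)$ has no base point.
\end{proof}

\end{document}
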